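\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\Abs}[1]{\Vert#1\Vert}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\Area}{{\rm Area}}
\newcommand{\bd}{{\sc Proof}.\ }

\begin{document}
\title[Anosov planes are amenable]{Planes with uniform Anosov diffeomorphisms are amenable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a plane which carries a uniform Anosov diffeomorphism
satisfies no linear isoperimetric inequality. In particular the hyperbolic
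plane carries none, and every compact surface lamination with a leafwise
Anosov map has a transverse invariant measure.
\end{abstract}

\maketitle

\section{Introduction}

P. Mendes \cite{Me} conjectured that a diffeomorphism of the plane which is
Anosov for a complete metric is conjugate either to a linear map or, like the
example of W. White \cite{W}, to a translation. J. Groisman and Z. Nitecki
\cite{GN} confirmed this for time one maps of flows, and S. Matsumoto
\cite{Ma} found a counterexample in general. In the constructions of White and
Matsumoto the metric is made to fit the map. Here we ask which geometries can
carry such a map. On a closed surface, negative curvature is ruled out by the
Euler characteristic. On the hyperbolic plane that obstruction disappears,
since there are many pairs of transverse foliations. We shall find another one.
We begin by saying which maps we consider.

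\begin{definition}\label{def}
Let $X$ be a surface, not necessarily connected, with a complete continuous
Riemannian metric. A $C^1$ diffeomorphism $F$ of $X$ is a {\em uniform Anosov
diffeomorphism} if it preserves two transverse foliations $\FF^u$ and $\FF^s$,
with $C^1$ leaves tangent to continuous line fields, and if the following hold.
\\
(1) There are $C_0,\lambda>0$ such that
$\Abs{DF^n\vert_{T\FF^s}}\leq C_0e^{-\lambda n}$ and
$\Abs{DF^{-n}\vert_{T\FF^u}}\leq C_0e^{-\lambda n}$ for all $n\geq0$.
\\
(2) $DF$ and $DF^{-1}$ are bounded.
\\
(3) There is $K\geq1$ such that every point is the center $\varphi(0)$ of a
$C^1$ chart $\varphi:[-1,1]^2\to X$ with $\Abs{(D\varphi)^{\pm1}}\leq K$, in
which $\FF^u$ has slope at most $\frac1{10}$ over the first axis and $\FF^s$
has slope at most $\frac1{10}$ over the second.
\end{definition}

Condition (3) holds when $X$ has bounded geometry and the line fields are
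uniformly continuous and uniformly transverse. So this is essentially the notion
introduced by S. Ben Ovadia and J. DeWitt \cite{BD}. Two familiar maps of the
hyperbolic plane come close to satisfying it. The map $(x,y)\mapsto(x,2y)$ of
the upper half plane contracts the horizontal foliation, but is isometric along
the vertical one. The lift of a pseudo-Anosov map expands one foliation and
contracts another, but these have singularities.

By a {\em rectangle} we mean an embedded square whose horizontal segments lie
in leaves of $\FF^u$ and whose vertical segments lie in leaves of $\FF^s$. The
length of a curve is written $\abs{\cdot}$. The universal cover of $X$ is taken
component by component.

\medskip
{\sc Main Theorem}. {\em
Suppose that $X$ carries a uniform Anosov diffeomorphism. Then for every $H>0$
the universal cover of $X$ contains a rectangle $R$ with
$$\Area(R)>H(\abs{\partial R}+1).$$
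In particular, a plane with a uniform Anosov diffeomorphism is amenable, that
is, its Cheeger constant is zero.}

\medskip
No recurrence, invariant area or pinching of the rates is assumed. On a complete
simply connected surface of curvature at most $-1$, the area of a disc is at
most the length of its boundary. Hence we get:

\begin{corollary}\label{c1}
There is no uniform Anosov diffeomorphism on the hyperbolic plane, on any
complete surface of curvature at most $-1$, or on any Riemannian covering of a
closed surface of negative Euler characteristic.
\end{corollary}

Disconnected surfaces are allowed for the sake of laminations. Let $\Lambda$ be a
nonempty compact metrizable space laminated by $C^1$ surfaces, with a continuous
leafwise metric. Call a homeomorphism $F$ of $\Lambda$ {\em leafwise Anosov} if
it maps leaves diffeomorphically onto leaves and preserves two transverse
foliations of the leaves satisfying (1), the leafwise derivative and the two
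line fields being continuous on $\Lambda$.

\begin{theorem}\label{t1}
If $\Lambda$ admits a leafwise Anosov homeomorphism, then it has a nonzero
holonomy invariant transverse measure, and it has no continuous leafwise metric
of curvature $-1$.
\end{theorem}

For a lamination by Riemann surfaces this means, by the uniformization theorem of
A. Candel \cite{C}, that some leaf is covered by $\C$. There is no restriction
on the codimension. Since strong stable and unstable bundles are uniquely
integrable, the following is a special case.

\begin{corollary}\label{c2}
Let $f$ be a partially hyperbolic diffeomorphism of a closed manifold of any
dimension, with $\dim E^s=\dim E^u=1$. Every nonempty compact invariant lamination
tangent to $E^s\oplus E^u$ has a nonzero transverse invariant measure, and has no
continuous leafwise metric of curvature $-1$.
\end{corollary}

Recent restrictions on open Anosov surfaces assume that periodic points are dense.
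Under this assumption Ben Ovadia and DeWitt \cite{BD} constructed Margulis
measures, and R. Ures and T. Yu \cite{UY} showed that a surface of finite type
must be the torus. Laminations as in Corollary \ref{c2} have been studied in
$3$-manifolds, because of the ergodicity conjecture of F. Rodriguez Hertz,
J. Rodriguez Hertz and Ures \cite{HHU}. There, hyperbolic leaves were excluded
under various hypotheses by S. Fenley and R. Potrie \cite{FP1,FP2} and by
Z. Feng and Ures \cite{FU1,FU2}, by arguments which use the ambient manifold.
The Main Theorem shows that the obstruction lies in the leaves themselves. As a
by-product it gives a short route to that conjecture, which was settled in
\cite{FP2}; see the final remark.

Our proof follows an unstable segment which grows as slowly as possible. Segments
parallel to it have the same future, so they cannot be much longer than it. This
is a variant of the estimate used by M. Brin \cite{B} under a pinching
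hypothesis. A linear isoperimetric inequality then forces most of its pieces to
shrink when they slide along stable leaves in a given direction. We shall find a
piece which shrinks in both directions at the same time, and this turns out to be
incompatible with the same inequality. Sections 2 and 3 contain the estimates on
rectangles, Section 4 treats slow segments, and Section 5 concludes.

\section{Rectangles}

We lift $F$ to the universal cover, so that each component of $X$ is a plane.
Replacing $X$ by $X\times\Z$ and $F$ by $(x,k)\mapsto(F(x),k+1)$, we may orient
both foliations so that $F$ preserves the orientations. After passing to an
iterate, there is an integer $b\geq1$ such that
\begin{equation}\label{rates}
2\abs{J}\leq\abs{FJ}\leq2^b\abs{J},\qquad
2^{-b}\abs{V}\leq\abs{FV}\leq\tfrac12\abs{V}
\end{equation}
for every unstable segment $J$ and every stable segment $V$.

\begin{notation}
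The unstable segments which cross a rectangle are its {\em rows}, and they run
from left to right. The stable ones are its {\em columns}, and they run upward.
The boundary consists of the {\em bottom}, the {\em top} and two {\em sides}. A
{\em unit segment} is an unstable segment of length $1$. The letter $C$ denotes
positive constants, which do not depend on the points, segments and rectangles
considered.
\end{notation}

By Poincar\'e--Bendixson theory (see \cite{HR} for continuous foliations), every
leaf is a line, and a stable leaf meets an unstable leaf at most once. So a leaf
meets a rectangle in at most one row or column. For the same reason, two
rectangles placed next to each other along a common side, or on top of each other
along a common row, form a rectangle. The lengths of the rows and columns of a
rectangle vary continuously, since the line fields are continuous.

\begin{lemma}\label{box}
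There is $r\in(0,1)$ such that each $x\in X$ has a rectangle $B_x$ with the
following properties.
\\
{\rm (A)} The rows and columns of $B_x$ have length at most $1$.
\\
{\rm (B)} $B_x$ contains the closed ball of radius $2r$ about $x$.
\\
{\rm (C)} The row and the column through $x$ cut $B_x$ into four rectangles, each
of area at least $r^2$.

Moreover every ball of radius $r$ has area at least $1/C$. Every closed ball of
radius $2r$ has area at most $C$, and contains at most $C$ points at mutual
distances $\geq2r$.
\end{lemma}

\bd Work in the chart of Definition \ref{def} (3) centered at $x$, and put
$a=1/(10K)$. Near the origin, unstable and stable plaques are graphs of
$\frac1{10}$-Lipschitz functions over the first and second axis respectively.
Take the two plaques through the origin over $[-a,a]$. Each unstable plaque which
meets the stable one crosses exactly once each stable plaque which meets the
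unstable one. The crossing points form a rectangle $B_x$, and the bound on the
slopes gives
$$[-\tfrac a2,\tfrac a2]^2\subset B_x\subset[-2a,2a]^2.$$
Each of its four quarters contains a square of side $a/4$. All the assertions
follow with $r=a/(4K)$, since the chart distorts lengths by at most $K$. \qed

\medskip
Two points of a leaf which are within $2r$ in $X$ are therefore within $1$ along
the leaf. Taking points $2$ apart along a leaf, we get:

\begin{corollary}\label{sep}
A leaf segment of length $\ell$ contains at least $\ell/2$ points at mutual
distances $\geq2r$.
\end{corollary}

\begin{lemma}\label{thin}
If all the columns of a rectangle have length at most $r$, then any two rows $J$
and $J'$ satisfy $\abs{J'}\leq\abs{J}/r+1$. The same holds with rows and columns
exchanged.
\end{lemma}

\bd Cut $J$ into at most $\abs J/r+1$ pieces of length at most $r$. If $x$ is a
point of a piece, the columns through that piece lie in $B_x$ by (B). By (A) they
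meet $J'$ in a segment of length at most $1$. \qed

\begin{lemma}\label{exist}
Every unstable segment $J$ is the bottom of a rectangle whose longest column has
length exactly $r$. It is also the top of such a rectangle.
\end{lemma}

\bd If $\abs J\leq r$ and $x\in J$, the columns of $B_x$ through $J$ extend at
least $r$ above $J$. Raise a row from $J$ until the longest column below it has
length $r$. Next suppose that the claim holds for two adjacent segments. Of the
two sides issuing from their common endpoint, one contains the other. Lower the
top of the rectangle with the longer side until these sides agree. The union is
then a rectangle whose longest column has length $r$. The first assertion follows
by induction, and the second is symmetric. \qed

\begin{lemma}\label{area}
If all the rows of a rectangle $R$ have length at least $1$, and one of its sides
has length $\ell$, then $\Area(R)\geq r^2(\ell-2)/3$.
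\end{lemma}

\bd We may assume that $\ell>2$ and that the side is the left one. Choose at
least $(\ell-2)/3$ points on it, $3$ apart and at least $1$ from its ends,
measured along the side. For such a point $x$, the column of $B_x$ through $x$
lies in the side, and the right half of $B_x$ lies in $R$, both by (A). These
halves are disjoint, because they lie in different rows of $R$. Now use (C). \qed

\section{Consequences of a linear isoperimetric inequality}

Assume for contradiction that the Main Theorem fails. Thus there is $H>0$ such
that
\begin{equation}\label{iso}
\Area(R)\leq H(\abs{\partial R}+1)\quad\mbox{for every rectangle } R.
\end{equation}
From now on $C$ may depend on $H$.

\begin{lemma}\label{inside}
A leaf segment contained in a rectangle $R$ has length at most
$C(\abs{\partial R}+1)$.
\end{lemma}

\bd We count the points given by Corollary \ref{sep}. Those at distance at least
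$r$ from $\partial R$ are centers of disjoint open balls of radius $r$ contained
in $R$. So there are at most $C\Area(R)$ of them, and (\ref{iso}) applies. The
others lie in at most $\abs{\partial R}/r+1$ balls of radius $2r$, each of which
contains at most $C$ of them. \qed

\medskip
The following quantities measure how far a segment must slide before it becomes
short.

\begin{definition}
For an unstable segment $J$, let $h^+(J)$ be the infimum of the numbers $L$ for
which there is a rectangle with bottom $J$, top of length at most $1$, and both
sides of length at most $L$. Define $h^-(J)$ in the same way with top and bottom
exchanged. The infimum of the empty set is $\infty$.
\end{definition}

A long segment cannot become short quickly in both directions:

\begin{lemma}\label{both}
If $L\geq1$ and both $h^+(J)$ and $h^-(J)$ are less than $L$, then
$\abs J\leq CL^{1-1/b}$.
\end{lemma}

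\bd The segment $J$ is a row of a rectangle $R$ whose top and bottom have length
at most $1$ and whose sides have length at most $2L$. Choose an integer $t\geq0$
with $2^{bt}\leq L<2^{b(t+1)}$. By (\ref{rates}), $\abs{\partial F^tR}\leq6L$. So
Lemma \ref{inside} gives
$$2^t\abs J\leq\abs{F^tJ}\leq CL.$$
Since $2^t>\frac12L^{1/b}$, the lemma follows. \qed

\medskip
On the other hand, becoming short in one direction is passed on from a segment to
most of its pieces, whatever their size.

\begin{lemma}\label{inherit}
Let $R$ be a rectangle whose bottom has length $w$. Let $J_1,\dots,J_k$ be
subsegments of its top, with disjoint interiors and of length greater than $1$.
For any $L\geq4$, the number of indices with $h^-(J_i)>L$ is at most
$$w+C(\abs{\partial R}+1)/L.$$
\end{lemma}

\bd Let $R_i$ be the union of the columns of $R$ through $J_i$. At most $w$ of the
$R_i$ have a bottom longer than $1$. Cut each of the others along its highest row
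of length $1$, and call the upper part $R_i'$. All the rows of $R_i'$ have length
at least $1$. If $h^-(J_i)>L$, one side of $R_i'$ is longer than $L$, and Lemma
\ref{area} gives $\Area(R_i')\geq r^2L/6$. The $R_i'$ have disjoint interiors, so
(\ref{iso}) bounds the number of these indices. \qed

\section{Slow segments}

Let
$$\ell_t=\inf\{\abs{F^tJ}\mid J \mbox{ is a unit segment}\},\qquad t\geq0.$$
An unstable segment $J$ with $\abs J\geq1$ contains at least $\abs J/2$ unit
segments with disjoint interiors. Hence $\abs{F^tJ}\geq\ell_t\abs J/2$, and in
particular $\ell_{s+t}\geq\ell_s\ell_t/2$. By Fekete's lemma and (\ref{rates}),
the limit
$$\kappa=\lim_{t\to\infty}\ell_t^{1/t}$$
exists and lies in $[2,2^b]$.

\begin{notation}
Let $q$ be a large integer, and put
$$p=8b^2q,\qquad n=8b^2p,\qquad N=2n,$$
$$E=q\cdot\max_{0\leq t\leq N}\max\{\ell_t\kappa^{-t},\ \kappa^t\ell_t^{-1}\}.$$
Then $E\geq q$ and $\log E=o(q)$ as $q\to\infty$. We write $A\lesssim B$ if
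$A\leq E^CB$ for all large $q$, with an exponent $C$ independent of $q$ and of the
times and segments involved. The exponent in a conclusion may depend on the
exponents in the hypotheses. Thus constants and $N$ are $\lesssim1$, whereas
$\kappa^q$ is not.
\end{notation}

In this notation,
\begin{equation}\label{grow}
\abs{F^tJ}\gtrsim\kappa^t\abs J\qquad\mbox{if }\abs J\geq1,\ \ 0\leq t\leq N.
\end{equation}
For $0\leq m\leq N$, call a unit segment $J$ {\em $m$-slow} if
$\abs{F^mJ}\lesssim\kappa^m$.

\begin{lemma}\label{slow}
Let $J$ be $m$-slow and let $0\leq j\leq m$. Then $J$ is $j$-slow, and $F^jJ$
contains $\gtrsim\kappa^j$ unit segments with disjoint interiors which are
$(m-j)$-slow.
\end{lemma}

\bd The first assertion is (\ref{grow}) applied to $F^jJ$ with $t=m-j$. For the
second, $F^jJ$ contains $k\geq\ell_j/2$ unit segments with disjoint interiors. For
at least half of them the image by $F^{m-j}$ has length at most
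$2\abs{F^mJ}/k\lesssim\kappa^{m-j}$. \qed

\medskip
The next proposition says that almost every piece of a slow segment, at some time
depending on the piece, becomes short quickly in a prescribed direction.

\begin{proposition}\label{pinch}
Let $q\leq m\leq N$, let $J$ be $m$-slow, and let $J_1,\dots,J_k$ be subsegments of
$J$ with disjoint interiors. Fix a sign $\pm$. For all but $\lesssim1$ of the
indices $i$, there is an integer $t$ such that
$$\frac m{4b}\leq t\leq m\qquad\mbox{and}\qquad h^\pm(F^tJ_i)\lesssim\kappa^t.$$
\end{proposition}

\bd We treat the sign $+$, the other being symmetric. Number the $J_i$ from left
to right. By Lemma \ref{exist} there is a rectangle $R$ with bottom $J$ such that
the longest column of $F^mR$ has length $r$. By Lemma \ref{thin}, the rows of
$F^mR$ have length $\lesssim\kappa^m$. Then (\ref{grow}) shows that
\begin{equation}\label{rows}
\mbox{every row of $F^tR$ has length }\lesssim\kappa^t,\qquad 0\leq t\leq m.
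\end{equation}

Next we show that all the columns of $R$ are long. By (\ref{rows}) with $t=0$,
there is $j\leq C\log E$ such that all the rows of $F^{-j}R$ have length at most
$r$. Some column of $F^{-j}R$ has length at least $2^mr$. So for any column $V$ of
$R$, Lemma \ref{thin} gives
$$2^mr\leq\abs{F^{-j}V}/r+1\leq2^{bj}\abs V/r+1.$$
Since $j=o(q)$ and $m\geq q$, we have $\abs V\geq2^{m/2}$ for large $q$.

Let $V_i$ be the column of $R$ through the left endpoint of $J_i$, and let $t_i$
be the least integer $t\geq0$ with $\abs{F^tV_i}\leq\kappa^t$. As
$\abs{F^mV_i}\leq r$, we have $t_i\leq m$. From
$2^{m/2}2^{-bt_i}\leq\kappa^{t_i}\leq2^{bt_i}$ we get $t_i\geq m/(4b)$. The
minimality of $t_i$ gives
\begin{equation}\label{critical}
2^{-2b}\kappa^{t_i}\leq\abs{F^{t_i}V_i}\leq\kappa^{t_i}.
\end{equation}

Now fix $t$ and consider the indices with $t_i=t$. There are at most $N$ values of
$t$, so it suffices to prove the conclusion for all but $\lesssim1$ of these
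indices. We may assume that there are at least two of them. Let $S$ be the part of
$F^tR$ between the first and the last of the corresponding columns $F^tV_i$. By
(\ref{rows}), (\ref{critical}) and (\ref{iso}),
$$\abs{\partial S}\lesssim\kappa^t,\qquad\Area(S)\lesssim\kappa^t.$$
Discard the last index. For each of the others, let $S_i$ be the union of the
columns of $F^tR$ through $F^tJ_i$. These rectangles lie in $S$ and have disjoint
interiors.

If all the rows of $S_i$ have length at least $1$, then
$\Area(S_i)\gtrsim\kappa^t$ by Lemma \ref{area} and (\ref{critical}). So this
happens for $\lesssim1$ indices. For any other index, $S_i$ has a row of length
less than $1$, which by continuity we may take above the bottom. The sides of
$S_i$ have length $\lesssim\kappa^t$ by Lemma \ref{inside} applied to $S$. The part
of $S_i$ below that row shows that $h^+(F^tJ_i)\lesssim\kappa^t$. \qed

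\section{Final step}

The two signs in Proposition \ref{pinch} give unrelated times, so we cannot yet
apply Lemma \ref{both}. We shall use the proposition on two different time scales.
In (I) we find a rectangle below a long segment whose boundary is under control
for $p$ consecutive iterates. In (II) we look above the same segment during these
iterates, and reach a contradiction. In (III) we deduce Theorem \ref{t1}.

\bigskip
(I) {\sc The lower rectangle}.

Choose a unit segment $I$ with $\abs{F^NI}\leq2\ell_N$. It is $N$-slow, and hence
$n$-slow. By Lemma \ref{slow}, $I$ contains $\gtrsim\kappa^p$ subsegments $J$ with
disjoint interiors such that $F^pJ$ is an $(N-p)$-slow unit segment. Apply
Proposition \ref{pinch} to them, with $m=n$ and the sign $-$. For large $q$ they
are not all exceptional. So there are one such $J$ and an integer $t$ with
$$2bp\leq t\leq n,\qquad h^-(F^tJ)\lesssim\kappa^t.$$
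Take a rectangle with top $F^tJ$, bottom of length at most $1$, and sides of
length $\lesssim\kappa^t$. Let $Q$ be its image by $F^p$.

The top of $Q$ is $F^tJ'$, where $J'=F^pJ$. As $t+p\leq N-p$, the unit segment $J'$
is $(t+p)$-slow. Let $0\leq s\leq p$. The top of $F^sQ$ has length
$\lesssim\kappa^{t+s}$, its sides have length $\lesssim\kappa^t$, and its bottom
has length at most $2^{2bp}\leq2^t\leq\kappa^t$. Thus
\begin{equation}\label{window}
\abs{\partial F^sQ}\lesssim\kappa^{t+s},\qquad
\abs{\mbox{bottom of }F^sQ}\leq\kappa^t,\qquad 0\leq s\leq p.
\end{equation}

\bigskip
(II) {\sc A piece which shrinks in both directions}.

By Lemma \ref{slow} applied to $J'$, the top of $Q$ contains $k\gtrsim\kappa^t$ unit
segments with disjoint interiors which are $p$-slow. We also have
$k\lesssim\kappa^t$ by (\ref{window}). In each of them choose at least $\ell_q/2$
subsegments with disjoint interiors whose images by $F^q$ are unit segments. Call
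these subsegments {\em pieces}. Altogether there are $\gtrsim\kappa^{t+q}$ pieces.

Apply Proposition \ref{pinch} to each of the $k$ unit segments, with $m=p$ and the
sign $+$. For all but $\lesssim\kappa^t$ of the pieces $P$, there is an integer $s$
such that
\begin{equation}\label{up}
2bq\leq s\leq p,\qquad h^+(F^sP)\lesssim\kappa^s.
\end{equation}

For each $s$ in this range we have $s>q$, so $\abs{F^sP}>1$ for every piece $P$.
Apply Lemma \ref{inherit} to $F^sQ$ with $L=\kappa^s$. By (\ref{window}), the
number of pieces with $h^-(F^sP)>\kappa^s$ is $\lesssim\kappa^t$. There are at most
$p\lesssim1$ values of $s$. So all but $\lesssim\kappa^t$ of the pieces satisfy
\begin{equation}\label{down}
h^-(F^sP)\leq\kappa^s\qquad\mbox{for {\em every} integer }s\in[2bq,p].
\end{equation}

For large $q$ the pieces outnumber the exceptions. Hence there are a piece $P$ and
an integer $s\in[2bq,p]$ for which both $h^+(F^sP)$ and $h^-(F^sP)$ are
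$\lesssim\kappa^s$. Since $F^qP$ is a unit segment, (\ref{grow}) and Lemma
\ref{both} give
$$\kappa^{s-q}\lesssim\abs{F^sP}\lesssim\kappa^{s-s/b}\leq\kappa^{s-2q}.$$
Thus $\kappa^q\lesssim1$, which is false. Therefore (\ref{iso}) cannot hold, and
the Main Theorem is proved.

\bigskip
(III) {\sc Proof of Theorem \ref{t1}}.

Let $X$ be the disjoint union of the leaves in one orbit of $F$. Since $\Lambda$ is
compact, $X$ is complete and condition (2) of Definition \ref{def} holds. So does
(3): cover $\Lambda$ by finitely many flow boxes in which the two line fields are
uniformly continuous, and use small affine charts in the plaques. This is true for
any continuous leafwise metric. By Corollary \ref{c1}, none of these metrics has
curvature $-1$.

The measure is obtained by the averaging argument of S. Goodman and J. Plante
\cite{GP}, which we recall. Take rectangles $R_k$ in the universal cover of $X$
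with $\Area(R_k)>k(\abs{\partial R_k}+1)$. Push the normalized area of $R_k$ forward
to a probability measure $\nu_k$ on $\Lambda$. Passing to a subsequence, assume that
$\nu_k$ converges to $\nu$.

Let $D\times T$ be an open flow box whose plaques have intrinsic diameter at most
$r$ and area bounded below. Let $\tau_k$ be the measure on $T$ which counts the
lifts of plaques contained in $R_k$, divided by $\Area(R_k)$. These measures have
bounded mass, and so have a vague limit point $\tau$. The lifts of plaques which
meet $\partial R_k$ are disjoint and lie within $r$ of $\partial R_k$. By Lemma
\ref{box} their total area is at most $C(\abs{\partial R_k}+1)$, which is negligible
compared with $\Area(R_k)$. Hence for every continuous function $\psi$ with compact
support in the box,
$$\int\psi\,d\nu=\int_T\Big(\int_{D\times\{z\}}\psi\,d\Area\Big)d\tau(z).$$
This formula determines $\tau$ from $\nu$. So where two boxes overlap, their
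measures $\tau$ correspond under holonomy. They are not all zero, since $\nu$ is a
probability measure. This proves Theorem \ref{t1}.

\bigskip
{\sc Final remark}. Let $f$ be a volume preserving $C^2$ partially hyperbolic
diffeomorphism of a closed $3$-manifold whose fundamental group is not virtually
solvable. The conjecture of \cite{HHU} predicts that $f$ is ergodic, and Fenley and
Potrie \cite{FP2} proved this through a classification of partially hyperbolic
diffeomorphisms. The Main Theorem can take the place of the classification. If $f$
is not accessible, there is a nonempty compact invariant lamination tangent to
$E^s\oplus E^u$ \cite{HHU}. The universal covers of its leaves are uniformly Gromov
hyperbolic \cite[Section 5]{FP1}, and for such a lamination this amounts to a
uniform linear isoperimetric inequality. That is impossible, so $f$ is accessible,
and hence ergodic by \cite{BW}.

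Our argument is confined to surfaces. We do not know whether the universal cover of
a uniform Anosov manifold of higher dimension must be amenable. This would imply that
closed manifolds with Anosov diffeomorphisms have amenable fundamental groups.

\end{document}
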